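\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lemme}[The]{Lemma}
\newtheorem{prop}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\bg}{\bar g}

\title{\normalsize\textbf{MEAN-FIELD UPPER BOUND FOR THE PERCOLATION\\ THRESHOLD OF TRANSITIVE GRAPHS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bernoulli bond percolation on a vertex-transitive simple graph of degree $\Delta$ and superlinear volume growth. We prove that its critical parameter is at most $C/\Delta$ for a universal constant $C$, as conjectured by Easo and Hutchcroft. This matches the branching process lower bound up to the value of $C$. The main step is to attach to the exploration of a cluster a family of martingales, one for each vertex, whose fluctuations are governed by the drop of the Green's function at that vertex. This observable is borrowed from the theory of the metric graph Gaussian free field. The resulting criterion does not require transitivity, and it also yields the sharp bound $(1+o(1))/\Delta$ when the random walk is unlikely to return to its starting point.
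\end{abstract}

\section{Introduction}\label{sec:intro}

On a graph of degree $\Delta$, percolation clusters are dominated by a branching process, and so the critical parameter is at least $1/(\Delta-1)$. Mean-field theory predicts that $1/\Delta$ is the correct order of magnitude. This fails for one-dimensional graphs, whose critical parameter equals $1$ however large the degree. We show here that, among transitive graphs, there is no other obstruction.

Throughout, $G=(V,E)$ is an infinite, connected, simple graph in which every vertex has degree $\Delta<\infty$. We write $x\sim y$ for neighbors and $B(n)$ for the ball of radius $n$ around a fixed vertex $o$. The graph is \emph{transitive} if its automorphism group $\Aut(G)$ acts transitively on $V$, and it has \emph{superlinear growth} if $\limsup_n |B(n)|/n=\infty$. Under $\P_p$, the edges are open independently with probability $p$, and
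\[
p_c(G)\stackrel{\text{def.}}{=}\sup\big\{p\in[0,1]:\ \P_p(o\leftrightarrow\infty)=0\big\},
\]
where $\leftrightarrow$ denotes connection by a path of open edges. Our main result is the following.

\begin{The}\label{thm:main}
There exists a universal constant $C<\infty$ such that every transitive graph $G$ of superlinear growth satisfies
\begin{equation}\label{eq:main}
\frac1{\Delta-1}\leq p_c(G)\leq \frac{C}{\Delta}.
\end{equation}
\end{The}

The upper bound was conjectured by Easo and Hutchcroft \cite[Section~7]{EH}. Let us review what was known. The qualitative statement $p_c<1$, which goes back to a conjecture of Benjamini and Schramm \cite{BS}, was proved by Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} through a comparison with the Gaussian free field. Hutchcroft and Tointon \cite{HT} obtained bounds depending only on the degree. Panagiotis and Severo \cite{PS} then showed that $p_c\leq1-\eps$ for a universal $\eps>0$ on Cayley graphs. We refer to Easo, Severo and Tassion \cite{EST} for an approach by counting cutsets, which covers all uniformly transient graphs, and to Bassil \cite{Ba} for a recent gap theorem for site percolation. To our knowledge, no bound tending to zero as $\Delta\to\infty$ was available for the whole class of graphs in Theorem~\ref{thm:main}.

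Bounds of order $1/\Delta$ were known for particular families. They hold when the edge Cheeger constant is comparable to $\Delta$, by \cite{BS}. One has $p_c\sim 1/\Delta$ on $\Z^d$ as $d\to\infty$ by Kesten \cite{Ke}, and on spread-out lattices by Penrose \cite{Pe}. Spanos and Tointon \cite{ST} extended the latter result to the spread-out versions of any fixed transitive graph of superlinear polynomial growth.

The Cartesian product of $\Z^3$ with a complete graph on $n$ vertices illustrates one difficulty with the general case. The random walk stays in its initial clique for a time of order $n$, and its return probability at time $n$ is of order $1/n$. Hence the uniform heat kernel decay on which the interpolation of \cite{DGRSY} relies is not available as $\Delta\to\infty$.

\bigskip

Our starting point is an idea of Drewitz, Pr\'evost and Rodriguez \cite{DPR}. In their study of the Gaussian free field on metric graphs, they measure a cluster $K$ as seen from a vertex $z$ by the amount by which killing on $K$ lowers the Green's function at $z$. They compute the law of this drop on any graph with killing whose sign clusters are bounded, thereby extending a formula of Lupu \cite{Lu}. Bernoulli percolation comes with no underlying field and no such formula. We will nevertheless construct a field, simultaneously with the cluster, whose fluctuations at $z$ are controlled by the same drop.

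This leads to a criterion for percolation in terms of the Green's function alone. Let $g(x,y)$ be the expected number of visits to $y$ by the simple random walk started at $x$, and put $\bg=\sup_z g(z,z)$. Given $D,r\geq1$, we consider the condition
\begin{equation}\label{eq:G}\tag{$G_{D,r}$}
\bg\leq D\quad\text{and}\quad \big|\{y\in V:\ g(z,y)>s\}\big|\leq D\Delta s^{-r}\quad\text{for all }z\in V,\ s\in(0,1].
\end{equation}
The factor $\Delta$ is essential: in the above example, $g(z,\cdot)$ is of order one on the whole clique of $z$.

\begin{The}\label{thm:green}
Let $G$ be a $\Delta$-regular graph, not necessarily transitive, which satisfies \eqref{eq:G}.
\begin{itemize}
\item[(i)] There exists $C=C(D,r)$ such that $\P_p(z\leftrightarrow\infty)\geq\frac14$ for all $z\in V$ and $C/\Delta\leq p\leq1$. In particular, $p_c(G)\leq C/\Delta$.
\item[(ii)] For every $\eps\in(0,1]$ there exists $\delta_0=\delta_0(\eps,D,r)>0$ such that $p_c(G)\leq(1+\eps)/\Delta$ as soon as $\bg\leq1+\delta_0$.
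\end{itemize}
\end{The}

The field is constructed in Section~\ref{sec:drop}, and Theorem~\ref{thm:green} is proved in Section~\ref{sec:green}. It cannot suffice for Theorem~\ref{thm:main}, since graphs of quadratic growth are recurrent. The complement is the following alternative, proved in Section~\ref{sec:transitive}.

\begin{prop}\label{P:alt}
There exist universal constants $C,D<\infty$ such that every transitive graph $G$ of superlinear growth has at least one of the following properties:
\begin{itemize}
\item[(a)] $G$ satisfies \eqref{eq:G} with $r=2$;
\item[(b)] $G$ has polynomial growth and $p_c(G)\leq C/\Delta$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $\Delta(\Delta-1)^{n-1}$ self-avoiding paths of length $n$ from $o$, which gives the lower bound. The upper bound follows from Theorem~\ref{thm:green}(i) in case (a) of Proposition~\ref{P:alt}, and is part of the statement in case (b).
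\end{proof}

We record two consequences. First, graphs of superpolynomial growth fall into case (a). Hence, by Theorem~\ref{thm:green}(ii), for any sequence $(G_n)$ of transitive graphs of superpolynomial growth with degrees $\Delta_n$,
\begin{equation}\label{eq:sharp}
\bg(G_n)\to1\quad\text{implies}\quad \Delta_n\,p_c(G_n)\to1 .
\end{equation}
Second, the random-cluster representation of the Ising model at inverse temperature $\beta$ dominates Bernoulli percolation of parameter $\tanh\beta$. Together with the classical bound by self-avoiding paths, this shows that the critical inverse temperature satisfies
\begin{equation}\label{eq:ising}
\frac1{\Delta-1}\leq\tanh\beta_c(G)\leq\frac C\Delta
\end{equation}
for all graphs as in Theorem~\ref{thm:main}. Our proof gives no numerical value for $C$, because Proposition~\ref{P:alt} uses the structure theory of transitive graphs.

\section{The drop of the Green's function along an exploration}\label{sec:drop}

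In this section we only assume that $\bg<\infty$. We fix a finite non-empty set $\Lambda\subset V$ and $t\in[1,\Delta]$, and we set
\[
p=\frac t\Delta,\qquad \rho=\frac{\bg}{t},\qquad K_0=V\setminus\Lambda .
\]
We write $\omega_e$ for the indicator that the edge $e$ is open, $\E$ for the expectation under $\P_p$, and $\|\cdot\|_q$ for the norm of $L^q(\P_p)$. For $K\supset K_0$, let $g_K$ be the Green's function of the walk killed on $K$, and abbreviate $g_0=g_{K_0}$. The function $g_K$ is symmetric, bounded by $\bg$, and vanishes when one of its arguments is in $K$. By the strong Markov property,
\begin{equation}\label{eq:onepoint}
g_K(z,z)-g_{K\cup\{y\}}(z,z)=\frac{g_K(z,y)^2}{g_K(y,y)}\qquad\text{for all }z\in V,\ y\notin K.
\end{equation}

We explore the open cluster of $K_0$ one edge at a time, following a fixed ordering of the edges. After $n$ steps, we have examined $n$ edges and found a set $K_n\supset K_0$, each vertex $x$ of which has received a \emph{value} $a(x)\geq0$. Initially, $a=1$ on $K_0$. A pair $(x,y)$ of neighbors is \emph{active} at time $n$ if $x\in K_n$, $y\notin K_n$, and the edge between them has not been examined. We define
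\begin{equation}\label{eq:h}
h_n(z)\stackrel{\text{def.}}{=}
\begin{cases}
a(z)&\text{if }z\in K_n,\\[1mm]
\displaystyle\frac1\Delta\sum_{(x,y)\text{ active}}a(x)\,g_{K_n}(z,y)&\text{if }z\notin K_n.
\end{cases}
\end{equation}
For $z\notin K_n$, this is the expected payoff of a walk started at $z$ which receives $a(x)$ if it enters $K_n$ at $x$ through an unexamined edge, and receives nothing if it enters through an examined one. In particular $h_0\equiv1$, and conditioning on the first step of the walk gives
\begin{equation}\label{eq:sub}
h_n(y)\leq\frac1\Delta\sum_{w\sim y}h_n(w)\qquad\text{for all }y\notin K_n .
\end{equation}

If there is an active pair, we take the first one, say $(x_n,y_n)$, and examine its edge $e_n$. If $e_n$ is closed, we let $K_{n+1}=K_n$. If it is open, we let $K_{n+1}=K_n\cup\{y_n\}$, we call $x_n$ the \emph{parent} of $y_n$, and we set
\begin{equation}\label{eq:value}
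a(y_n)\stackrel{\text{def.}}{=}h_n(y_n)+\frac{a(x_n)}{t}(1-p)\,g_{K_n}(y_n,y_n).
\end{equation}
In that case we also record the value of the parent and the drop of the Green's function,
\begin{equation}\label{eq:bd}
b(y_n)\stackrel{\text{def.}}{=}a(x_n),\qquad d_z(y_n)\stackrel{\text{def.}}{=}g_{K_n}(z,z)-g_{K_{n+1}}(z,z),\quad z\in\Lambda.
\end{equation}
After a bounded number of steps no active pair is left, and the process stays constant from then on. We denote its final state by $K_\infty$ and $h_\infty$. For the vertices $y\in\Lambda\setminus K_\infty$ we put $a(y)=b(y)=d_z(y)=0$. Finally, let $h^*(z)=\max_nh_n(z)$.

\begin{prop}\label{P:mart}
For every $z\in\Lambda$, the process $(h_n(z))_{n\geq0}$ is a non-negative martingale started at $1$, and $h_\infty(z)>0$ implies $z\leftrightarrow K_0$. Moreover, for every $q\geq2$ there exists $C(q)<\infty$ such that
\begin{equation}\label{eq:mart}
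\|h^*(z)\|_q\leq1+\rho\|b(z)\|_q+C(q)\frac{\sqrt{\bg}}{t}\,\Big\|\sum_{y\in\Lambda\setminus\{z\}}b(y)^2d_z(y)\Big\|_{q/2}^{1/2}.
\end{equation}
\end{prop}

Some comments on the origin of this construction are in order.

\begin{Rk}\label{R:mart}
\begin{enumerate}
\item[1)] (The free field). When one explores a cluster of the metric graph free field, the conditional mean of the field at $z$ is a continuous martingale whose quadratic variation is exactly the drop of the Green's function at $z$. Such exploration martingales were introduced by Lupu and Werner \cite{LW} and developed by Ding and Wirth \cite{DW}. The law of the total drop is identified in \cite[Proposition~2.1]{DPR}. We do not use that formula. What we take from \cite{DPR} is the observable, and the fact that it can be controlled uniformly over the killed subgraphs which an exploration produces. In \eqref{eq:mart}, the drops $d_z(y)$ appear weighted by the random factors $b(y)^2/t^2$.
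\item[2)] (Multiplicative noise). As the proof will show, \eqref{eq:value} amounts to multiplying the payoff of $e_n$ by $\omega_{e_n}/p$. In this respect $h_n$ resembles the partition function of a directed polymer, or the martingale attached by Sabot and Zeng \cite{SZ} to the vertex-reinforced jump process. Here the sets $K_n$ themselves depend on the noise, and this is the main obstacle in Section~\ref{sec:green}.
\end{enumerate}
\end{Rk}

\begin{proof}[Proof of Proposition~\ref{P:mart}]
We claim that at each step of the exploration, for all $z\in V$,
\begin{equation}\label{eq:incr}
h_{n+1}(z)=h_n(z)+\frac{a(x_n)}{t}\,(\omega_{e_n}-p)\,g_{K_n}(z,y_n).
\end{equation}
This is trivial for $z\in K_n$. For $z\notin K_n$, call $F(z)$ the right-hand side. Since $(\omega_{e_n}-p)/t=(\omega_{e_n}/p-1)/\Delta$, the quantity $F(z)$ is the expected payoff at time $n$ after the payoff of $e_n$ has been changed from $a(x_n)$ to $a(x_n)\omega_{e_n}/p$. If $e_n$ is closed, this is $h_{n+1}(z)$ by definition.

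Suppose that $e_n$ is open. Then $F(y_n)=a(y_n)$ by \eqref{eq:value}. For $z\notin K_{n+1}$, we apply the strong Markov property when the walk enters $K_{n+1}$. If it enters at $y_n$, its conditional expected payoff is $F(y_n)=a(y_n)$, and the edge it has used is unexamined, because neither endpoint lies in $K_n$. If it enters at a vertex of $K_n$, it uses an edge other than $e_n$, whose status has not changed. Hence $F(z)=h_{n+1}(z)$, and \eqref{eq:incr} is proved.

The variable $\omega_{e_n}$ is Bernoulli with parameter $p$ given the past, so $h_n(z)$ is a martingale. It is non-negative by \eqref{eq:h}. At the end no pair is active, so $h_\infty$ vanishes outside $K_\infty$, and every vertex of $K_\infty$ is connected to $K_0$.

We turn to \eqref{eq:mart}. The steps with $y_n=z$ decrease $h_n(z)$, except for at most one of them, which increases it by at most $\rho b(z)$. The remaining steps form the martingale
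\[
M_n=\sum_{k<n}c_k(\omega_{e_k}-p),\qquad\text{where }c_k=\frac{a(x_k)}t\,g_{K_k}(z,y_k)1\{y_k\neq z\}.
\]
Thus $h^*(z)\leq1+\rho b(z)+\max_n|M_n|$. As $(\omega_{e_k}-p)^2\leq\omega_{e_k}+p$, the quadratic variation of $M$ is at most $S+\widetilde S$, where $S=\sum_kc_k^2\omega_{e_k}$ and $\widetilde S=\sum_kc_k^2p$ is the compensator of $S$. We use two inequalities of Burkholder, Davis and Gundy, see \cite{Bu}: the norm $\|\max_n|M_n|\|_q$ is at most $C(q)$ times the $L^q$-norm of the square root of the quadratic variation, and $\|\widetilde S\|_{q/2}\leq C(q)\|S\|_{q/2}$. They give $\|\max_n|M_n|\|_q\leq C(q)\|S\|_{q/2}^{1/2}$. By \eqref{eq:onepoint}, one has $g_{K_k}(z,y_k)^2\leq\bg\,d_z(y_k)$ whenever $e_k$ is open. Therefore
\[
S\leq\frac{\bg}{t^2}\sum_{y\in\Lambda\setminus\{z\}}b(y)^2d_z(y),
\]
and \eqref{eq:mart} follows.
\end{proof}

The individual drops are random, but their distribution in space obeys deterministic bounds, whatever the order in which the vertices are found. For $z\in\Lambda$ and $s>0$, let
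\begin{equation}\label{eq:L}
L_s=L_s(z)\stackrel{\text{def.}}{=}\{y\in\Lambda:\ g_0(z,y)>s\}.
\end{equation}

\begin{Lemme}\label{L:drop}
For all $z\in\Lambda$ and $s>0$,
\begin{equation}\label{eq:drop}
\sum_{y\in\Lambda\setminus\{z\}}d_z(y)\leq\bg-1\qquad\text{and}\qquad\sum_{y\in\Lambda\setminus L_s}d_z(y)\leq s .
\end{equation}
\end{Lemme}

\begin{proof}
Give the weight $\Delta^{-k}$ to each walk of length $k\geq0$ from $z$ to $z$ inside $\Lambda$. Then $g_K(z,z)$ is the total weight of those walks which avoid $K$. A given walk is thus counted in at most one of the drops $d_z(y)$, and only if it visits $y$. So, for any $Y\subset\Lambda$, the sum $\sum_{y\in Y}d_z(y)$ is at most the total weight of the walks which visit $Y$. For $Y=\Lambda\setminus\{z\}$, this weight is $g_0(z,z)-1$. For general $Y$, decomposing at the first visit to $Y$ bounds it by $\max_{y\in Y}g_0(y,z)$.
\end{proof}

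\section{Proof of Theorem~\ref{thm:green}}\label{sec:green}

We keep the setup of Section~\ref{sec:drop} and assume \eqref{eq:G}. We fix an exponent $q\geq8r$. In this section, constants $C,C_1$ may depend on $D$, $r$ and $q$, but on nothing else. Let
\begin{equation}\label{eq:A}
A\stackrel{\text{def.}}{=}\max_{x\in V}\|h^*(x)\|_q,\qquad \delta\stackrel{\text{def.}}{=}\bg-1,\qquad\sigma\stackrel{\text{def.}}{=}2^{r/q}\rho .
\end{equation}
Note that $1\leq A<\infty$, since $h^*=1$ on $K_0$ and the exploration involves finitely many edges. Our aim is to bound $A$ uniformly in $\Lambda$.

We start with a simple observation. When an edge is examined from $x$, the value $a(x)\leq h^*(x)$ is already known, and the edge is then open with probability $p$. Hence, for all $y\in\Lambda$ and $x\sim y$,
\begin{equation}\label{eq:parent}
\E\big[b(y)^q1\{x\text{ is the parent of }y\}\big]\leq pA^q,\qquad\text{and so}\qquad\|b(y)\|_q\leq t^{1/q}A .
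\end{equation}
The variables $b(y)$ and $d_z(y)$ in \eqref{eq:mart} may be strongly correlated, so we will replace $b$ by its maximum over level sets. A union bound based on \eqref{eq:parent} would then cost a factor $\Delta^{1/q}$. The main ingredient of the proof is that this factor can be avoided.

\begin{prop}\label{P:max}
If $\sigma<1$, then for all $z\in\Lambda$ and $s\in(0,1]$,
\begin{equation}\label{eq:max}
\beta(s)\stackrel{\textnormal{def.}}{=}\Big\|\max_{y\in L_s(z)}b(y)\Big\|_q\leq\frac{C}{1-\sigma}\,t^{1/q}s^{-r/q}A,
\end{equation}
where a maximum over the empty set is $0$.
\end{prop}

We first deduce the theorem from this estimate.

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Suppose that $\sigma<1$ and let $z\in\Lambda$. We split the sum in \eqref{eq:mart} according to whether $y\in L_1$ or $y\in L_{2^{-j}}\setminus L_{2^{1-j}}$ for some $j\geq1$. The other vertices satisfy $g_0(z,y)=0$ and do not contribute. By Lemma~\ref{L:drop} and the triangle inequality,
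\[
\Big\|\sum_{y\in\Lambda\setminus\{z\}}b(y)^2d_z(y)\Big\|_{q/2}\leq\delta\,\beta(1)^2+\sum_{j\geq1}\min\{\delta,2^{1-j}\}\,\beta(2^{-j})^2 .
\]
We have $\delta\leq\sqrt{D\delta}$ and $\min\{\delta,2^{1-j}\}\leq\sqrt\delta\,2^{(1-j)/2}$, while $2^{2jr/q}\leq2^{j/4}$. By Proposition~\ref{P:max}, the right-hand side is therefore at most $C\sqrt\delta\,(1-\sigma)^{-2}t^{2/q}A^2$. We insert this bound and \eqref{eq:parent} in \eqref{eq:mart}, use $t^{1/q-1}\leq t^{-7/8}$, and take the maximum over $z$. This yields
\begin{equation}\label{eq:kappa}
A\leq1+\kappa A,\qquad\text{where }\kappa\stackrel{\text{def.}}{=}t^{-7/8}\Big(\bg+\frac{C_1\delta^{1/4}}{1-\sigma}\Big).
\end{equation}
If $\kappa<1$, then $A\leq(1-\kappa)^{-1}$, because $A$ is finite. By Proposition~\ref{P:mart} and H\"older's inequality,
\[
1=\E[h_\infty(z)]\leq A\,\P_p(z\leftrightarrow V\setminus\Lambda)^{1-1/q}.
\]
Since $\kappa$ does not depend on $\Lambda$, we may let $\Lambda$ increase to $V$, and we conclude that
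\begin{equation}\label{eq:theta}
\P_{t/\Delta}(z\leftrightarrow\infty)\geq(1-\kappa)^2\qquad\text{whenever }\sigma<1\text{ and }\kappa<1 .
\end{equation}

For (i), take $q=8r$. If $t$ exceeds a constant $C(D,r)$, then $\sigma\leq\frac12$ and $\kappa\leq\frac12$, and \eqref{eq:theta} gives the first claim. The bound $p_c\leq C/\Delta$ follows if $C\leq\Delta$, and is trivial otherwise.

For (ii), take $t=1+\eps\leq2\leq\Delta$, and choose $q\geq8r$ with $2^{r/q}\leq1+\eps/4$. If $\delta\leq\eps/4$, then $\sigma\leq(1+\eps/4)^2/(1+\eps)<1$. As $\delta\to0$, the number $\kappa$ then tends to $(1+\eps)^{-7/8}<1$, at a speed which depends only on $\eps$, $D$ and $r$. The claim follows from \eqref{eq:theta}.
\end{proof}

It remains to prove Proposition~\ref{P:max}. By \eqref{eq:sub}, a large value of $h_n$ at one unexplored vertex forces a large average over its $\Delta$ neighbors. This gains a factor $\Delta$, provided that the neighborhood of $L_s$ is not much larger than a level set. We write $N(L)$ for the set of vertices which have a neighbor in $L$.

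\begin{Lemme}\label{L:flux}
For all $z\in\Lambda$ and $s\in(0,1]$, at most $2\Delta/s$ edges join $L_s$ to $V\setminus L_{s/2}$, and
\begin{equation}\label{eq:nbhd}
|N(L_s)|\leq(2^rD+2)\,\Delta s^{-r}.
\end{equation}
\end{Lemme}

\begin{proof}
For $x\in\Lambda$, one has $\sum_{y\sim x}(g_0(z,x)-g_0(z,y))=\Delta1\{x=z\}$. We sum over $x\in L_{s/2}$. The edges inside $L_{s/2}$ cancel, and since $g_0(z,z)\geq1$, we obtain
\[
\sum_{x\in L_{s/2},\ y\notin L_{s/2},\ x\sim y}\big(g_0(z,x)-g_0(z,y)\big)=\Delta .
\]
All the terms are positive, and those with $x\in L_s$ exceed $s/2$. This proves the first claim. It follows that $|N(L_s)|\leq|L_{s/2}|+2\Delta/s$, and \eqref{eq:nbhd} is a consequence of \eqref{eq:G} and $g_0\leq g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:max}]
Let $\alpha(s)=\|\max_{y\in L_s}a(y)\|_q$. If $y\in L_s$ is found at step $n$, then $a(y)\leq h_n(y)+\rho b(y)$ by \eqref{eq:value}. By \eqref{eq:sub} and Jensen's inequality,
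\[
h_n(y)^q\leq\frac1\Delta\sum_{w\sim y}h^*(w)^q\leq\frac1\Delta\sum_{w\in N(L_s)}h^*(w)^q .
\]
The last expression depends neither on $y$ nor on $n$, and its expectation is at most $|N(L_s)|A^q/\Delta$. In view of \eqref{eq:nbhd}, we get
\begin{equation}\label{eq:alpha}
\alpha(s)\leq Cs^{-r/q}A+\rho\beta(s).
\end{equation}
Next, if the parent of $y\in L_s$ lies in $L_{s/2}$, then $b(y)\leq\max_{x\in L_{s/2}}a(x)$. Otherwise, $y$ was found through one of the at most $2\Delta/s$ edges of Lemma~\ref{L:flux}. Summing the first bound of \eqref{eq:parent} over these edges, we find
\begin{equation}\label{eq:beta}
\beta(s)\leq\alpha(s/2)+(2t/s)^{1/q}A .
\end{equation}
As $t\geq1$ and $r\geq1$, the inequalities \eqref{eq:alpha} and \eqref{eq:beta} combine to
\[
\beta(s)\leq Ct^{1/q}s^{-r/q}A+\rho\beta(s/2),\qquad s\in(0,1].
\]
Iterating $k$ times gives $\beta(s)\leq Ct^{1/q}s^{-r/q}A\sum_{i<k}\sigma^i+\rho^k\beta(2^{-k}s)$. The last term vanishes as $k\to\infty$, since $\rho<1$ and $\beta$ is bounded by $\|\max_{y\in\Lambda}b(y)\|_q<\infty$.
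\end{proof}

\section{Proof of Proposition~\ref{P:alt}}\label{sec:transitive}

From now on $G$ is transitive, $\Gamma=\Aut(G)$, and all constants are universal. As in \cite{HT}, we distinguish two cases by means of the finitary structure theorem of Tessera and Tointon \cite{TT1}, which builds on the work of Breuillard, Green and Tao \cite{BGT}. We state only the part that we need, for the tripling constant $81$.

\begin{The}[{\cite[Section~2]{TT1}}]\label{thm:TT}
There exist integers $n_0,m\geq1$ with the following property. Let $G$ be a connected, locally finite, transitive graph such that
\begin{equation}\label{eq:tripling}
|B(3n)|\leq81|B(n)|\qquad\text{for some }n\geq n_0 .
\end{equation}
Then $\Gamma$ has a normal subgroup $H$ with finite orbits, such that $\Gamma/H$ is finitely generated, acts on the quotient graph $G/H$ with finite vertex stabilizers, and has a normal nilpotent subgroup of index at most $m$.
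\end{The}

Proposition~\ref{P:alt} is the conjunction of the next two lemmas.

\begin{Lemme}\label{L:fast}
If \eqref{eq:tripling} fails, then $G$ satisfies \eqref{eq:G} with $r=2$ and a universal constant $D$.
\end{Lemme}

\begin{Lemme}\label{L:slow}
If \eqref{eq:tripling} holds and $G$ has superlinear growth, then $G$ has polynomial growth and $p_c(G)\leq C/\Delta$.
\end{Lemme}

The bound on $\bg$ in Lemma~\ref{L:fast} is a special case of a theorem of Tessera and Tointon \cite{TT2}. We also need the off-diagonal bound, and we derive both from an $L^2$ form of the inequality of Coulhon and Saloff-Coste \cite{CSC}. We include its proof, since it matters that the constant does not depend on the degree and that $G$ may be non-unimodular. Let $\mathcal E(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2$.

\begin{Lemme}\label{L:FK}
If $R\geq1$ and $f:V\to[0,\infty)$ is supported on at most $|B(R)|/2$ vertices, then $\sum_xf(x)^2\leq13R^2\mathcal E(f)$.
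\end{Lemme}

\begin{proof}
The group $\Gamma$ is locally compact, with compact open stabilizers $\Gamma_v$. Let $\mu$ be the left Haar measure with $\mu(\Gamma_o)=1$. Each set $\{\gamma:\gamma v=x\}$ is a left coset of $\Gamma_v$, so that $\int F(\gamma v)\,d\mu(\gamma)=\mu(\Gamma_v)\sum_xF(x)$ for all $F\geq0$. Assume that $f\neq0$ and normalize it so that $\sum_xf(x)^2=1$. Put $\eta=\sqrt{2\mathcal E(f)}$ and $f_v(\gamma)=f(\gamma v)$. In this proof, norms and scalar products are those of $L^2(\mu)$. For $w\sim v$,
\[
\|f_v-f_w\|^2\leq\int\sum_{y\sim\gamma v}\big(f(\gamma v)-f(y)\big)^2d\mu(\gamma)=2\mu(\Gamma_v)\mathcal E(f)=\eta^2\|f_v\|^2 .
\]
Since $\|f_o\|=1$, induction along a path from $o$ gives $\|f_w-f_o\|\leq(1+\eta)^R-1$ for all $w\in B(R)$, whence $\langle f_o,f_w\rangle\geq2-e^{\eta R}$. On the other hand, by the Cauchy--Schwarz inequality,
\[
\sum_{w\in B(R)}\langle f_o,f_w\rangle\leq\Big(\sum_xf(x)\Big)^2\leq\frac{|B(R)|}2 .
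\]
It follows that $\eta R\geq\log\frac32$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:fast}]
By assumption, $|B(3^kn_0)|\geq81^k\Delta$ for all $k\geq0$. Given $N\geq0$, we apply Lemma~\ref{L:FK} with $R=3^kn_0$, where $k\geq0$ is minimal such that $81^k\geq2N$. This shows that
\begin{equation}\label{eq:FK}
\sum_xf(x)^2\leq C(1+\sqrt N)\,\mathcal E(f)\qquad\text{for all }f\geq0\text{ supported on at most }N\Delta\text{ vertices.}
\end{equation}
Fix a finite set $\Lambda\ni z$, recall \eqref{eq:L}, and let $n(s)=|L_s|/\Delta$. The function $f=\min\{(g_0(z,\cdot)-s)_+,s\}$ is supported on $L_s$ and equals $s$ on $L_{2s}$. Being a non-decreasing contraction of $g_0(z,\cdot)$, it satisfies
\[
\mathcal E(f)\leq\sum_{\{x,y\}\in E}\big(f(x)-f(y)\big)\big(g_0(z,x)-g_0(z,y)\big)=\Delta f(z)\leq\Delta s .
\]
Thus \eqref{eq:FK} yields
\begin{equation}\label{eq:rec}
n(2s)\leq\frac Cs\big(1+\sqrt{n(s)}\big)\qquad\text{for all }s>0 .
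\end{equation}
The number $S=\sup_{s\in(0,1]}s^2n(s)$ is finite, as $\Lambda$ is, and \eqref{eq:rec} gives $S\leq2C(1+2\sqrt S)$. Hence $S$ is bounded by a universal constant, which is the required estimate on level sets.

For $s\geq1$, one has $n(s)\leq n(1)\leq S$, so \eqref{eq:rec} also provides a universal $s_0$ with $|L_{s_0}|\leq\Delta/2$. As $G$ is simple, the walk leaves $L_{s_0}$ with probability at least $\frac12$ at each step, and so spends at most $2$ steps there on average before its first exit. By the strong Markov property at that exit, $g_0(z,z)\leq2+s_0$. All these bounds are uniform in $\Lambda$, and we conclude by letting $\Lambda$ increase to $V$.
\end{proof}

We now turn to Lemma~\ref{L:slow}, whose assumptions are in force from here on. Projecting a nilpotent group onto $\Z^2$ is a classical way to prove that $p_c<1$, see for instance \cite{HT}. The new point is to carry this out with edges that are open with probability of order $1/\Delta$ only.

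By Theorem~\ref{thm:TT}, the graph $G$ is quasi-isometric to $\Gamma/H$, and thus to a finitely generated nilpotent normal subgroup $\mathcal N$ of $\Gamma/H$ of index at most $m$. In particular, $G$ has polynomial growth. As the growth is superlinear, $\mathcal N$ is not virtually cyclic. A finitely generated nilpotent group whose abelianization has rank at most one is virtually cyclic, so $\mathcal N$ admits a homomorphism onto $\Z^2$.

Let $\Gamma'$ be the preimage of $\mathcal N$ in $\Gamma$. It is a normal subgroup of index at most $m$, and it comes with a surjective homomorphism $\chi:\Gamma'\to\Z^2$. Vertex stabilizers have finite image in $\mathcal N$, so $\chi$ vanishes on them. The group $\Gamma'$ has $k\leq m$ orbits on $V$, which we call \emph{types}. By normality, every element of $\Gamma$ permutes the types.

We choose representatives $o_1,\dots,o_k$ of the types which form a connected set. This can be done one at a time: as long as some type is missing, an edge joins a represented type to a missing one, and we translate that edge by an element of $\Gamma'$. We then define $\Phi(\gamma o_i)=\chi(\gamma)$ for $\gamma\in\Gamma'$. The displacements $\Phi(y)-\Phi(x)$, $x\sim y$, form a finite symmetric set which generates $\Z^2$. Choose two of them whose determinant is maximal in absolute value, and compose $\Phi$ and $\chi$ with the linear map sending them to the standard basis $\mathbf e_1,\mathbf e_2$ of $\R^2$. By Cramer's rule, we now have
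\begin{equation}\label{eq:Phi}
|\Phi(x)-\Phi(y)|_\infty\leq1\ \text{ for }x\sim y,\qquad\Phi(\gamma x)=\Phi(x)+\chi(\gamma)\ \text{ for }\gamma\in\Gamma'.
\end{equation}
The map $\Phi$ is constant on each connected set $\gamma\{o_1,\dots,o_k\}$, $\gamma\in\Gamma'$. Extending an edge at both ends inside such sets, we see that
\begin{equation}\label{eq:paths}
\begin{array}{c}
\text{each of }\pm\mathbf e_1,\pm\mathbf e_2\text{ is the total displacement of a path}\\
\text{of length at most }2m\text{ between two vertices of type }1.
\end{array}
\end{equation}

A prescribed edge is rarely open. The next lemma shows that its displacement can nevertheless be imitated with high probability, up to the error $\zeta=1/(8m)$. By a \emph{layer}, we mean an independent percolation configuration of parameter $p$.

\begin{Lemme}\label{L:move}
There exists a universal $t_0$ such that the following holds if $p=t_0/\Delta\leq1$. Let $y\in V$, and let $u\sim u'$ with $u$ of the same type as $y$. With probability at least $1-1/(32m)$, the union of two layers contains an open path in $\{x:|\Phi(x)-\Phi(y)|_\infty\leq2\}$ from $y$ to a vertex $y'$ of the same type as $u'$, such that
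\begin{equation}\label{eq:move}
\big|\Phi(y')-\Phi(y)-(\Phi(u')-\Phi(u))\big|_\infty\leq\zeta .
\end{equation}
\end{Lemme}

We postpone the proof and first complete the argument.

\begin{proof}[Proof of Lemma~\ref{L:slow}]
We may assume that $\Delta\geq t_0$, since otherwise $p_c\leq1\leq t_0/\Delta$. We call \emph{move} an application of Lemma~\ref{L:move}, and each move will use two new layers. Starting from any vertex of type $1$, at most $2m$ successful moves along one of the paths in \eqref{eq:paths} lead to another vertex of type $1$. The displacement is a prescribed element of $\{\pm\mathbf e_1,\pm\mathbf e_2\}$, up to an error of at most $2m\zeta=\frac14$ in each coordinate. We call this a \emph{step}.

A vertex $y$ of type $1$ is said to be \emph{near} $v\in\Z^2$ if $|\Phi(y)-v|_\infty\leq1$. Let $y$ be near $v$, and let $v'$ be a neighbor of $v$ in $\Z^2$. An \emph{attempt} for $(v,v')$ proceeds as follows, starting from $y$. As long as the current vertex $x$ is not near $v'$, we pick a coordinate in which $\Phi(x)$ and $v'$ differ by more than $1$, and make a step towards $v'$ in this coordinate. The attempt fails if one of its moves does.

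The $\ell^1$-distance from $\Phi(x)$ to $v'$ is at most $3$ initially, and each step reduces it by at least $\frac12$. So at most $4$ steps, and $8m$ moves, are needed. Whatever the vertex $y$, the attempt thus connects $y$ to a vertex near $v'$ with probability at least $\frac34$. It uses at most $16m$ layers, and only edges whose endpoints are mapped by $\Phi$ into $v'+[-R_0,R_0]^2$, where $R_0=16m+2$.

We color the oriented edges $(v,v')$ of $\Z^2$ with a universal number $J$ of colors, so that these squares are disjoint for distinct edges of the same color, and we reserve $16m$ layers for each color. Different attempts then use independent variables. We declare the origin of $\Z^2$ occupied, with witness $o_1$. As long as possible, we choose an untried edge $(v,v')$ from an occupied site to an unoccupied one, and run the attempt from the witness of $v$. If it succeeds, $v'$ becomes occupied and the vertex reached is its witness.

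Each edge of $\Z^2$ is tried at most once, and succeeds with probability at least $\frac34$ given the past. By the usual coupling, as in \cite{GM}, the occupied set dominates the cluster of the origin for bond percolation on $\Z^2$ with parameter $\frac34$. It is therefore infinite with positive probability. On this event $\Phi$ is unbounded on the witnesses, all of which are connected to $o_1$ in the union of the layers. This union is a Bernoulli percolation of parameter at most $16mJt_0/\Delta$, and the lemma follows.
\end{proof}

It remains to provide the:

\begin{proof}[Proof of Lemma~\ref{L:move}]
We first construct a dense subgraph through $y$ on which $\Phi$ varies little. Let $\gamma_1,\dots,\gamma_l$, $l\leq m$, be such that $\Gamma=\bigcup_i\Gamma'\gamma_i$, and let $\Psi=(\Phi\circ\gamma_1,\dots,\Phi\circ\gamma_l):V\to\R^{2l}$. By \eqref{eq:Phi}, the map $\Psi$ is $1$-Lipschitz for the supremum norm. We tile $\R^{2l}$ by half-open cubes of side $\zeta$, and partition $V$ into \emph{cells}: two vertices are in the same cell if they have the same type and $\Psi$ maps them to the same cube. Each cell is joined by edges to at most $J_0=m(2/\zeta+3)^{2m}$ cells, possibly including itself.

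By polynomial growth, there is a ball $B=B(R+1)$ with $|B|\leq2|B(R)|$, and this ball spans at least $\Delta|B|/4$ edges. Consider the unordered pairs $\{U,U'\}$ of traces of cells on $B$ which are joined by an edge, the case $U=U'$ being allowed. The sum of $|U\cup U'|$ over these pairs is at most $J_0|B|$. Hence, for one such pair, the number of edges with one end in $U$ and the other in $U'$ is at least $d\,|U\cup U'|$, where $d=\Delta/(4J_0)$. From the graph formed by these edges, we delete vertices of degree less than $d$ one at a time. Each deletion removes fewer than $d$ edges, so we are left with a non-empty graph $W$ of minimal degree at least $d$.

Pick a vertex $w$ of $W$, say $w\in U$, and $\gamma\in\Gamma$ with $\gamma w=y$. By \eqref{eq:Phi}, the map $\Phi\circ\gamma$ differs from one of the maps $\Phi\circ\gamma_i$ by a constant. After replacing $W$ and $U$ by their images under $\gamma$, we may thus assume that:
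\begin{itemize}
\item $y$ belongs to $W$ and to $U$, and every edge of $W$ has an end in $U$;
\item every $x\in U$ has the type of $y$ and satisfies $|\Phi(x)-\Phi(y)|_\infty\leq\zeta$.
\end{itemize}
In particular, $|\Phi(x)-\Phi(y)|_\infty\leq2$ on $W$ and on all neighbors of $U$.

Using the first layer, we grow a tree in $W$ from the root $y$, treating its vertices in the order of their discovery, until it has at least $d/2$ vertices or none is left to treat. The vertex being treated has at least $d/2$ neighbors in $W$ outside the tree, and the edges leading to them have not been looked at before. If at least two of these edges are open, we add two of the corresponding neighbors as its children. Otherwise it gets no child. Given the past, the latter happens with probability at most
\[
\xi=P\big(\mathrm{Bin}(\lceil d/2\rceil,p)\leq1\big).
\]
Since $pd=t_0/(4J_0)$, we have $\xi\to0$ as $t_0\to\infty$, uniformly in $\Delta$. A branching process with two children with probability $1-\xi\geq\frac12$, and none otherwise, dies out with probability $\xi/(1-\xi)\leq2\xi$. So the tree reaches $d/2$ vertices with probability at least $1-2\xi$. Each of its vertices outside $U$ is one of the two children of a vertex in $U$. On this event, at least $d/6$ vertices of the tree therefore lie in $U$.

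For each such vertex $x$, choose $\gamma_x\in\Gamma'$ with $\gamma_xu=x$, and consider the edge from $x$ to $\gamma_xu'$. An edge arises in this way from at most two vertices $x$, so we obtain at least $d/12$ distinct edges. With conditional probability at least $1-e^{-pd/12}$, one of them is open in the second layer. Its endpoint $y'=\gamma_xu'$ has the type of $u'$, and $\Phi(y')=\Phi(x)+\Phi(u')-\Phi(u)$ by \eqref{eq:Phi}, which gives \eqref{eq:move}. We conclude by choosing $t_0$ so large that $2\xi+e^{-t_0/(48J_0)}\leq1/(32m)$.
\end{proof}

\end{document}
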